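# Event horizons and trapped surfaces developing from weak-field data for a liquid ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a ball of perfect fluid with positive surface density, surrounded by vacuum. The equation of state is causal and asymptotically linear at high density. For every $\varepsilon>0$ and every sufficiently small mass we construct smooth spherically symmetric Cauchy data which satisfy $2m/R\le\varepsilon$ *everywhere* and collapse to a Schwarzschild black hole. The data are also $\varepsilon$-close to flat data in scale-invariant norms. No shock and no negative pressure occurs outside the black hole, and the density there is bounded independently of the mass. The horizon is stable under spherical variations of the data, and the trapped surfaces are stable under variations without symmetry.

The star consists of a Friedmann core, an ultra-relativistic pulse and an almost expansion-free surface layer. The main step is to join these flows so that they stay smooth while the radius shrinks by an arbitrarily large factor.

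## 1. Introduction

Let $R$ be the area radius of a spherically symmetric spacetime and $m$ its Misner–Sharp mass. Alfes and Müller zum Hagen [1] proved that a liquid ball can form an event horizon from *innocuous* data, i.e. data on a spacelike hypersurface $S$ meeting neither the horizon nor the trapped region. They prescribe data on the horizon and solve backwards for a short time. Their $S$ therefore lies near the horizon, with $2m/R$ close to 1 at the surface of the star.

Burtscher and LeFloch [2] (see also [3]) later obtained trapped spheres in weak solutions with $p=c^2\rho$, from large localized data on a null cone. They do not treat a vacuum boundary or an event horizon. Stańczy and Bors [4] obtain trapping from rest when $\max 2m/R$ is close to 1. Collapse from dispersed data is known for dust [5], for collisionless matter close to dust [6], and in vacuum [7, 8]. A strongly compressed liquid is not close to dust, since its pressure is comparable to its density.

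For a liquid ball it is natural to ask for three properties:

(i) the gravitational field on $S$ is *arbitrarily weak*;

(ii) the solution stays *smooth*, with positive pressure from the centre to the free surface, until the whole star has crossed an event horizon;

(iii) this behaviour is *stable*.

To our knowledge (i) and (ii) have not been achieved together. We obtain all three (Theorems 8 and 10). Property (i) takes the form

$$\sup_S\frac{2m}{R}+\|\bar g-e\|_{L^\infty}+\|\partial\bar g\|_{L^3}+\|K\|_{L^3}+\|T(\nu,\nu)\|_{L^{3/2}}\le\varepsilon. \tag{1}$$

Here $\bar g$, $K$, $\nu$ are the metric, extrinsic curvature and unit normal of $S\cong\mathbb R^3$, and $e$ is the Euclidean metric. Every term is scale invariant. We need one assumption not made in [1], namely (3) below, which concerns only the limit $\rho\to\infty$.

As in [1], we solve backwards from an auxiliary hypersurface, but now over an arbitrarily long range of radii. The mass is carried by a short pulse, in the spirit of [7]. The frozen-pulse approximation, power-law solutions and Riemann invariants of ultra-relativistic spherical flow are familiar in astrophysics [9–11]. Near the surface we exchange the roles of space and time, as in control theory [12]. The new ingredients are the transition solutions of Lemma 3 and their use to connect a regular centre to a free surface.

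## 2. Assumptions, definitions, and coordinates

We use geometric units and *assume* a smooth equation of state $p(\rho)$ for $\rho\ge\rho_b>0$, with sound speed $c>0$, such that

$$p(\rho_b)=0,\qquad 0<c^2:=p'(\rho)<1, \tag{2}$$

$$c\to c_\infty\in\,]0,1[\quad\text{and}\quad\rho\,p''(\rho)\to0\qquad\text{as }\rho\to\infty. \tag{3}$$

Examples are the laws $p=c^2(\rho-\rho_b)$ with constant $c$, including the bag model. No convexity is required. Any law with (2) can be made to satisfy (3) by changing it above an arbitrarily high density. We continue $p$ smoothly a little below $\rho_b$; the final solution does not involve this continuation.

We *define*

$$\Phi=\int_{\rho_b}^{\rho}\frac{c\,d\rho}{\rho+p},\qquad h=\exp\int_0^\Phi c\,d\Phi,\qquad n=\rho_b\exp\int_0^\Phi\frac{d\Phi}{c}. \tag{4}$$

Then $nh=\rho+p$ and $dp=n\,dh$. The quantities $\Phi,h,n$ tend to infinity with $\rho$, and

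$$c\to c_\infty,\qquad \frac{dc}{d\Phi}=\frac{(\rho+p)p''}{2c^2}\to0\qquad\text{as }\Phi\to\infty. \tag{5}$$

Let $M>0$, which will be the total mass. We put $R=Mr$ and $m=M\mu$, and use an ingoing null coordinate $x$:

$$g=M^2\left[-4e^{2\beta}F\,dx^2+4e^\beta dx\,dr+r^2d\omega^2\right],\qquad F=1-\frac{2\mu}{r}. \tag{6}$$

The fluid vector is

$$u=\frac{1}{2M\sqrt w}\left[e^{-\beta}w\,\partial_x-(1-Fw)\,\partial_r\right],\qquad w>0. \tag{7}$$

In flat space $w=(1-v)/(1+v)$, where $v$ is the speed of infall. Our unknowns are

$$\mathbf U=(I_+,I_-,\beta,\mu),\qquad I_\pm=\tfrac12\log w\pm\Phi .$$

*Definition 1.* A *$\delta$-chart* about $x_0$ replaces $x$ by $\xi=(x-x_0)/\delta$ and $w$ by $w/\delta$, also in $I_\pm$. Within a chart we keep the letter $w$ for the rescaled quantity. The original variables correspond to $\delta=1$.

## 3. Einstein's equations in $(r,\xi)$-coordinates

Put $\kappa=2\pi M^2$ and, in a $\delta$-chart, $z=\delta Fw$. We use $r$ as evolution variable.

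**I)** *Evolution equations:*

$$\begin{aligned}[(1-z)\mp c(1+z)]\,\partial_rI_\pm={}&(1\pm c)\,w\,(e^{-\beta}\partial_\xi I_\pm+\delta\,\partial_rF)\\&\mp\frac{2c(1-z)}{r}+[(1+z)\mp c(1-z)]\,\partial_r\beta,\end{aligned} \tag{8}$$

$$\partial_r\beta=2\kappa\delta\,r\,nhw,\qquad \partial_r\mu=\kappa r^2[nh(1+z)-2p]. \tag{9}$$

**II)** *Constraint:*

$$\partial_\xi\mu=\kappa r^2nh\,e^\beta(1-z^2)/w. \tag{10}$$

*Lemma 2.* Let $\delta,\kappa>0$.

a) Einstein's equations for a perfect fluid imply (8)–(10). Conversely, they hold if (8), (9) hold and (10) holds at one point of each segment $\xi=\text{const}$.

b) Given (9), equation (10) holds on any flow line along which $p=0$ and $\mu$ is constant.

The *proof* is in Appendix A.

After (9) is substituted into (8), the system is diagonal wherever the brackets on the left of (8) are nonzero. For $\delta=\kappa=0$, $\beta=0$ and constant $\mu$, it reduces to the *limit equations*

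$$(1\mp c)(r\partial_rI_\pm-1)=(1\pm c)(rw\,\partial_\xi I_\pm-1). \tag{11}$$

For every equation of state these have the solutions

$$w=-\xi/r,\qquad n=\text{const}\cdot(|\xi|r)^{-3/2}\qquad(\xi<0), \tag{12}$$

$$w=5\xi/r,\qquad h=\text{const}\cdot(\xi r^5)^{-3/10}\qquad(\xi>0). \tag{13}$$

Indeed, the pair $(r\partial_rI_\pm-1,\ rw\partial_\xi I_\pm-1)$ equals $-\frac32(1\pm c,\ 1\mp c)$ for (12), and $\frac32(-1\mp c^{-1},\ 1\mp c^{-1})$ for (13).

The flow lines $d\xi/dr=-w$ of (13) are the curves $\xi r^5=\text{const}$. The density is constant along them, so one of them can serve as a free surface.

For constant $c$, with $k=(1+c)/(1-c)$, there is also the *frozen* solution

$$I_\pm=(1-k^{\pm1})\log r. \tag{14}$$

It has $w=r^{2-k-1/k}$ and $nh\propto r^{-k-1/k}$, so $r^2nh/w$ is constant.

*Lemma 3.* Let $c\in\,]0,1[$ be constant and $L>1$. There are $X>0$ and smooth solutions $\mathbf U^{\rm in}$, $\mathbf U^{\rm out}$ of (11) on $[1,L]\times\mathbb R$, with $w\le \text{const}\cdot(1+|\xi|)$, such that

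a) $\mathbf U^{\rm in}$ has the form (12) for $\xi\le-X$ and equals (14) for $\xi\ge X$;

b) $\mathbf U^{\rm out}$ equals (14) for $\xi\le-X$ and has the form (13) for $\xi\ge X$.

The *proof* is in Section 5.

To return from (11) to Einstein's equations we use a standard perturbation property of diagonal systems

$$\partial_\tau U_j=\lambda_j(\tau,y,\mathbf U)\,\partial_yU_j+f_j(\tau,y,\mathbf U). \tag{15}$$

We call $D=\{\tau_0\le\tau\le\tau_1,\ g_-(\tau)\le y\le g_+(\tau)\}$ *determinate* for a solution if $g_-'>\max|\lambda_j|$ on its left side and $-g_+'>\max|\lambda_j|$ on its right side. Coefficients, data and solutions are smooth.

*Lemma 4.* a) Two solutions whose data at $\tau_0$ agree where both are given coincide on the intersection of their determinate domains.

b) Let $D$ be determinate for a solution $\bar{\mathbf U}$. Vary the data, and the coefficients near the graph of $\bar{\mathbf U}$, sufficiently little in $C^1$. Then the new problem has a solution on all of $D$. It tends to $\bar{\mathbf U}$ in $C^1(D)$ as the variation tends to zero.

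c) Uniqueness and b) also hold for the mixed problem on a rectangle with non-characteristic sides, on which the entering components are given functions of $\tau$ and of the leaving components. These functions may be varied in $C^1$, provided the corner conditions hold to all orders.

The *proof* is in Appendix B.

## 4. Constructing black hole spacetimes from weak-field data

We fix $L\ge20$. Symbols $O(\cdot)$ and $o(1)$ refer to $M\to0$, with $L$ and all parameters chosen before $M$ held fixed.

### 4.1. The core

*Lemma 5.* Let $N>27L^3\rho_b$ and $x_c\in\,]-L,0[$. For small $M$ there is an open Friedmann solution on

$$V_C=\{-L\le x\le x_c,\ 0\le r\le L\}$$

with $\rho>\rho_b$, and with $0<\mu=O(\kappa r^3)$ for $r>0$. It has smooth coordinates $(t,\mathbf y)$, with $|\mathbf y|=r$ and with $t=2x-r$ for $r\ge1/2$, in which $M^{-2}g$ tends to the Minkowski metric in $C^\infty$. For $r\ge1/2$,

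$$w\to\frac{|x|}{|x|+r},\qquad n\to N\,[4|x|(|x|+r)]^{-3/2},\qquad\beta\to0\qquad\text{in }C^\infty. \tag{16}$$

*Proof.* On $\bar t+\bar r<0$ put $s=(\bar t^2-\bar r^2)^{1/2}$. The contracting open Friedmann metric is

$$M^2(a(s)/s)^2(-d\bar t^2+d\bar r^2+\bar r^2d\omega^2).$$

Its flow lines are $\bar r/\bar t=\text{const}$, and

$$n=Na^{-3},\qquad s\,a'=a\left(1+\tfrac43\kappa\rho a^2\right)^{1/2}.$$

Take $a(1)=1$. As $\kappa\to0$, $a\to s$ smoothly on compact subsets of $]0,3L]$, and there $n>\rho_b$.

Set $x=(\bar t+\bar r)/2$, $r=a\bar r/s$ and $t=\bar t+\chi(r)(\bar r-r)$, where $\chi$ is a cutoff equal to 0 for $r\le1/4$ and to 1 for $r\ge1/2$. In the limit $s^2=4|x|(|x|+r)\le8L^2$ on $V_C$, and the speed of infall is $r/|\bar t|$. This gives (16). Finally, $m=\frac{4\pi}3\rho R^3$. ∎

### 4.2. The surface layer

*Lemma 6.* Let $b>X>0$. For small $\delta,\kappa>0$, equations (8)–(10) have a smooth solution on $\{r\ge1,\ X\le\xi\le br^{-5}\}$ with the following properties.

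a) The curve $B=\{\xi=br^{-5}\}$ is a flow line on which $\Phi=\beta=0$ and $\mu=1$. Everywhere $\partial_\xi\Phi<0$.

b) As $\delta,\kappa\to0$, the solution tends in $C^1$ to (13) with $h=(b/\xi r^5)^{3/10}$, $\beta=0$, $\mu=1$. Moreover $\beta$ and $\partial_\xi\beta$ are $O(\kappa\delta)$.

*Proof.* We evolve away from $B$, using $\tau=\log(b/\xi r^5)$ and $y=\log r$. An equation $\partial_rU_j=\lambda_j\partial_\xi U_j+f_j$ becomes

$$(5-r\lambda_j/\xi)\,\partial_\tau U_j=\partial_yU_j-rf_j .$$

On (13) the bracket equals $5$ or $5(1-k^{\pm1})$, where now $k=k(\Phi)$. It is nonzero and depends on $\tau$ only. Hence a sufficiently wide trapezoid over $\tau=0$ is determinate and contains our domain.

On $\tau=0$ prescribe

$$\Phi=\beta=0,\qquad\mu=1,\qquad\frac{w}{1-\delta Fw}=\frac{5\xi}{r}.$$

By (7), $B$ is then a flow line. Lemma 4 b) gives the solution and its convergence, and hence $\partial_\xi\Phi<0$. Lemma 2 gives (10). The bounds on $\beta$ follow by integrating (9) from $B$ and differentiating in $\xi$. ∎

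### 4.3. The pulse joining core and surface layer

In the original variables put $\mathcal E=\kappa r^2nh/w$.

*Theorem 7.* There are $x_c\in[-\frac18,0[$, $N$ and $\rho_*$ such that, for all small $M$, the core $V_C$ extends as a smooth perfect fluid spacetime to

$$V_P=\{1\le r\le L,\ x_c\le x\le x_B(r)\},\qquad 0<x_B\le\tfrac58,$$

with the following properties.

a) $B=\{x=x_B(r)\}$ is a flow line with $\rho=\rho_b$, $\partial_x\rho<0$, $\beta=0$, $\mu=1$. Elsewhere in $V_C\cup V_P$ we have $\rho_b<\rho\le\rho_*$. The oscillation of $x_B$ is $O(\kappa)$.

b) On $V_P$ we have $w<1$ and $0<\mu\le1$. The functions $\beta$, $\partial_r\beta$, $\partial_x\beta$, $\partial_r\mu$ are $o(1)$ uniformly.

c) $\mathcal E=O(1)$ on $V_P$, and $\mathcal E\le4$ outside an $x$-interval of length $O(\kappa)$.

*Proof. Step 1: the models.* Apply Lemma 3 with $c=c_\infty$. Let $D_0\supset[1,L]\times[-1,1]$ be a trapezoid with base $[-A,A]$ at $r=1$ which is determinate for (14). Choose $C$ so that the characteristic speeds of $\mathbf U^{\rm in}$ and $\mathbf U^{\rm out}$ are less than $C|\xi|$ for $|\xi|\ge X$. Put

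$$X_1=(X+A+1)e^{CL},\qquad X_2=3LX_1e^{CL},$$

$$D=\{1\le r\le L,\ |\xi|\le X_2e^{-C(r-1)}\},\qquad D^\pm=D\cap\{\pm\xi\ge(X+1)e^{C(r-1)}\}.$$

These three domains are determinate for both solutions. The set $D$ contains all points with $1\le r\le L$ and $|\xi|\le3LX_1$, and $D^\pm$ contains those among them with $\pm\xi\ge X_1$.

Our *models* are $\mathbf U^{\rm in}$, $\mathbf U^{\rm out}$ on $D$ and (14) on $D_0$. In each we increase $\Phi$ by a constant $\Phi_0$, and take $\beta=0$ and a constant $\mu\in[0,1]$. Define

$$\delta_2=\tfrac12\kappa\,(nh)(\Phi_0). \tag{17}$$

Regard the coefficients of (8), (9) as functions of $\Phi-\Phi_0$. We have $d\log(nh)/d\Phi=c+1/c$, $dp/d\Phi=c\,nh$ and $0\le p\le nh$. So $\kappa nh$ and $\kappa p$ are bounded in $C^1$ on compact sets by a constant times $\delta_2$. By (5), the coefficients therefore converge in $C^1$ on compact sets to those with $c=c_\infty$, $\delta=\kappa=0$, as $\delta,\delta_2,1/\Phi_0\to0$. This is uniform in the constant $\mu$.

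Lemma 4 b) thus yields $\eta>0$ with the following property.

**(P)** *Let $\delta,\delta_2,1/\Phi_0\le\eta$. Data at $r=1$ in a $\delta$-chart which are $\eta$-close in $C^1$ to those of a model have a solution of (8), (9) on the domain of that model. The solution is within $C^1$-distance 1 of the model, and the domains above remain determinate. It has $|z|<1$ and positive brackets on the left of (8). On $D_0$ it satisfies $\mathcal E(r,\xi)\le2\mathcal E(1,\xi)$.*

*Step 2: the parameters.* They are chosen in the order $\ell,\delta_1,\Phi_0,M$.

Choose $\ell<1/A$ so small that $w(0)=1$ and $|w'|\le\ell$ on $[-A,A]$ imply $\|\log w\|_{C^1}\le\eta/2$.

The *inner chart* is $x=\delta_1\xi$. In it the limit (16) reads

$$w=\frac{|\xi|}{r+\delta_1|\xi|},\qquad n=N\,[4\delta_1|\xi|(r+\delta_1|\xi|)]^{-3/2}.$$

Choose $N$ so that $\Phi$ agrees with the model $\mathbf U^{\rm in}$ at $(r,\xi)=(1,-X)$. By (5), the difference from that model tends to zero in $C^1(D\cap\{\xi\le-X\})$ as $\delta_1\to0$ and $\Phi_0\to\infty$, independently of each other.

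Likewise choose $b$ so that the limit in Lemma 6 agrees with the model $\mathbf U^{\rm out}$ at $(1,X)$. The difference tends to zero in $C^1(D\cap\{\xi\ge X\})$ as $\Phi_0\to\infty$.

Fix $\delta_1\le\eta$ small, with $\delta_1(X_2+2/\ell)\le1/16$. Then fix $\Phi_0\ge1/\eta$ large. We arrange that:

- both differences are below $\eta/2$, even after multiplication by a fixed cutoff, and are small enough to keep $D^\pm$ determinate;
- the solutions in (P) have $\Phi>0$, and their original $w$ is below 1 when $\delta\le\delta_1$;
- $N>27L^3\rho_b$ and $b>X_2L^5$.

The last item is possible because $N,b\to\infty$ with $\Phi_0$ at fixed $\delta_1$.

From now on only $M$ varies, and $\delta_2$ is a fixed multiple of $\kappa$. We take the core from Lemma 5, on $x\le-\delta_1X$. We take the surface layer from Lemma 6, in the *outer chart* $x=x_2+\delta_2\xi$, with $x_2$ still free.

*Step 3: data at $r=1$.* In the inner chart, for $|\xi|\le X_2$, let $(I_\pm,\beta)$ be those of the core for $\xi\le-X-1$ and those of the model $\mathbf U^{\rm in}$ for $\xi\ge-X$. Interpolate with the cutoff, and continue $\mu$ from the core by (10). In the outer chart treat the surface layer and $\mathbf U^{\rm out}$ in the mirror-image way.

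In both charts $\partial_\xi\mu=O(\kappa)$. Hence $\mu\to0$ and $\mu\to1$, respectively, in $C^1$, and (P) applies to both sets of data for small $M$.

Between these two pieces we set $\Phi=\Phi_0$ and $\beta=0$. Starting at $x=\delta_1X_2$, let the original $w$ decrease smoothly from $\delta_1$ to $\delta_2$ over an interval of length $2\delta_1/\ell$, with $|\partial_xw|\le\ell$. Afterwards let $w=\delta_2$. By (17), the constraint becomes

$$\partial_x\mu=2\,(\delta_2/w)(1-F^2w^2). \tag{18}$$

Thus $\mu\le\frac18+o(1)$ when $w$ reaches $\delta_2$, and from there on $\mu$ grows at the rate $2+o(1)$. We stop when $\mu$ attains the value of the outer data at $\xi=-X_2$, and attach the outer data there. This fixes $x_2$.

The assembled data are smooth and satisfy (10). The surface is $x_B=x_2+\delta_2br^{-5}\le\frac1{16}+\frac12+o(1)$.

*Step 4: the solution.* Property (P) gives solutions on the two copies of $D$.

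For $x_0\in[\delta_1X_1,\ x_2-\delta_2X_1]$ use the chart about $x_0$ with $\delta=w(1,x_0)$. Since $x_0\pm Aw(1,x_0)$ increases with $x_0$, the base of $D_0$ lies in $[\delta_1X,\ x_2-\delta_2X]$. On this base

$$\Phi=\Phi_0,\qquad\beta=0,\qquad w(0)=1,\qquad|\partial_\xi w|\le\ell,\qquad\partial_\xi\mu=O(\kappa).$$

So (P) gives a solution on each such copy of $D_0$.

By Lemma 4 a) all these solutions agree on overlaps. They also agree with the core on $D^-$ in the inner chart, and with the surface layer on $D^+$ in the outer chart. With $x_c=-\delta_1X_1$ they cover $V_P$. Einstein's equations hold by Lemma 2.

*Step 5: the bounds.* Part a) and $w<1$ follow from Step 2 and Lemmas 5 and 6. By (10), $\mu$ increases with $x$, from a positive value in the core to 1 on $B$.

By (9), $\partial_r\beta$ and $\partial_r\mu$ are $O(\kappa)$. The quantities $\partial_xw$ and $w\partial_x\Phi$ have the same form in every chart, so they are $O(1)$. Hence $\partial_r\partial_x\beta=O(\kappa)$. At $r=1$, both $\beta$ and $\partial_x\beta$ are $o(1)$, by (16) and Lemma 6 b). This proves b).

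In the inner copy of $D$ we have $\mathcal E=O(\kappa)$. On the lines $x=x_0$ of Step 4 we have $\mathcal E\le4\delta_2/w(1,x_0)\le4$. The remaining region has $x$-width $O(\delta_2)$. There the original $w$ is comparable to $\delta_2$, so $\mathcal E=O(1)$. This proves c). ∎

### 4.4. The final black hole spacetime

*Theorem 8.* Assume (2), (3), and let $\varepsilon\in\,]0,1[$. There are $M_*>0$ and $\rho_*<\infty$ with the following property. For **every** $M\in\,]0,M_*]$ there is a spherically symmetric spacetime $V=D^+(S)$, with $S\cong\mathbb R^3$ spacelike and asymptotically flat, such that:

a) $V$ consists of a fluid ball with regular centre and a Schwarzschild exterior of mass $M$. Metric and fluid are smooth up to the surface $B$. On $B$ we have $p=0$, and both fundamental forms are continuous. Inside, $\rho_b<\rho\le\rho_*$.

b) The data on $S$ satisfy (1), and every point of $S$ can send a signal to null infinity.

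c) Future null infinity is complete, and there is an event horizon $H$. The proper time along the centre from $S$ to $H$ is at least $M/\varepsilon$. Behind $H$ there are trapped spheres inside the fluid, and $V$ reaches the Schwarzschild singularity.

*Proof. The exterior.* Take the spacetime of Theorem 7, and use (6) with $\beta=0$, $\mu=1$ outside $B$. The metric is continuous.

Let $\nu_B$ be the unit normal of $B$. The second fundamental form of $B$ is determined by $\Gamma=\nu_B(R)$, which is continuous, and by the acceleration $\mathcal A$ of $u$. On either side,

$$u(\Gamma)=\mathcal A\,u(R)+\nabla^2R(u,\nu_B),\qquad\nabla^2R(u,\nu_B)=-4\pi R\,T(u,\nu_B)=0 .$$

Since $u(R)\ne0$, $\mathcal A$ is continuous too.

*The initial hypersurface.* Extend $t$ from the core by $t=2x-r$. Outside the core $M^2g^{-1}(dt,dt)=F-2e^{-\beta}<0$, so $t$ is a time function. Put

$$S=\{t=2-L\}.$$

Points with $t\ge2-L$ and $x\le\frac58$ have $r<L$ and $x>-L$. So the limits $r=L$ and $x=-L$ of our construction are not reached in the matter.

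*The horizon.* Let $H$ and $H'$ be the outgoing null cones through the spheres $r=2$ and $r=1.9$ of $B$. Outgoing rays satisfy $dr/dx=e^\beta F$, and $|F|\le1$ on $V_P$. Traced backwards over an $x$-interval of length at most $\frac34$, both cones therefore stay in $1.1\le r\le2.8$ and enter the core.

In the core $t-r$ changes by $o(1)$ along them. Hence they reach the centre at times $t\ge-7$, at proper time at least $(L-10)M$ after $S$. In the vacuum, $H$ is $r=2$, and $H'$ runs into $r=0$.

Let $V$ be the region between $S$ and $H'$. A past-directed causal curve from a point of $V$ stays outside or on the outgoing cone through that point, and $x$ does not increase along it. Until it meets $S$ it is thus confined to a compact set. Hence $V=D^+(S)$.

Outgoing rays outside $H$ reach the vacuum with $r>2$ and escape, and no causal curve crosses $H$ outwards. Thus $H$ is the event horizon, and $S$ lies outside it. Null infinity is that of the Schwarzschild spacetime.

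A sphere is trapped when $F<0$. Take $r=1.95$ and $x=x_*:=\min x_B-\kappa$. By (10) and Theorem 7, $\mu=1-O(\kappa)$ there, while $H'$ has $r=1.9+O(\kappa)$ at $x_*$. So this sphere lies in the fluid part of $V$ and is trapped.

*The estimate (1).* We use the Cartesian coordinates $M\mathbf y$, $|\mathbf y|=r$. By scale invariance we may compute with $M^{-2}g$ and $M^2T(\nu,\nu)$ in the coordinates $(t,\mathbf y)$. Let $C_0$ denote absolute constants.

The core contributes $o(1)$, by Lemma 5. Outside the core, $M^{-2}g$ differs from the Minkowski metric by

$$\gamma=(1-e^{2\beta}F)(dt+dr)^2+2(e^\beta-1)(dt+dr)\,dr .$$

The set $S\cap V_P$ is a shell with $r\ge L-3$ and volume at most $C_0L^2$. On it, (7), (10) and Theorem 7 b) give

$$\frac{2\mu}r+|\gamma|\le\frac{C_0}{L}+o(1),\qquad|\partial\gamma|\le\frac{C_0(1+\mathcal E)}{L}+o(1),\qquad M^2T(\nu,\nu)\le\frac{C_0\,\mathcal E}{L^2}.$$

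In the vacuum part of $S$ we have $r\ge L-3$, $|\gamma|\le C_0/r$ and $|\partial\gamma|\le C_0/r^2$. The extrinsic curvature is bounded by $C_0|\partial\gamma|$.

By Theorem 7 c), the left side of (1) is therefore at most $C_0L^{-1/3}+o(1)$. Choose $L\ge20+1/\varepsilon$ with $C_0L^{-1/3}\le\varepsilon/2$, and then $M_*$ small. ∎

*Remark 9.* a) Small mass is *necessary* for (1). On a spacelike slice with $2m/R<1$, the Misner–Sharp equations give

$$\frac{dm}{dR}=4\pi R^2\,\frac{\rho-\vartheta p}{1+\vartheta}\quad\text{for some }|\vartheta|<1 .$$

The right side exceeds $2\pi R^2(\rho-p)\ge2\pi R^2\rho_b$. Since $R\ge2M/\varepsilon$ at the surface, $M^2\le3\varepsilon^3/(16\pi\rho_b)$. We do not claim that our $M_*$ is of this order.

b) The bound $\rho_*$ does not depend on $M$. Arbitrarily small black holes thus form at bounded rest-frame density. Their mass is supplied by the kinetic energy of the pulse, whose Lorentz factor is of order $1/M$. In the pulse the rescaled metric is uniformly close to the Vaidya metric with mass function $\mu(1,x)$.

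c) By uniqueness for the spherical initial-boundary value problem [13], $V$ is determined by its data on $S$.

For the next theorem we use Cauchy stability for the Einstein–Euler equations with $\rho+p>0$ and $0<p'<1$ [14, 15]. It states that on a compact subset of the domain of dependence of an open fluid region, any fixed number of derivatives of the solution depend continuously on the data in $C^j$, for $j$ large.

*Theorem 10.* Let $d_0$ be the data of Theorem 8. Let $d$ be smooth data satisfying the constraints and sufficiently $C^j$-close to $d_0$ on the closed fluid ball, for $j$ large.

a) Without any symmetry assumption, the development of $d$ contains a closed trapped surface.

b) Let $d$ be spherically symmetric data for a liquid ball with Schwarzschild exterior. Assume the corner conditions, in the sense that $d$ has a short-time solution smooth up to the surface. Then its development has an event horizon in the future of the initial ball. The solution is smooth, with positive interior pressure, up to and beyond that horizon.

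*Proof.* a) The causal past of the trapped sphere found above lies in $x\le x_*$, so it does not meet $B$. Cauchy stability applies, and trappedness is an open condition.

b) Use the mass of $d$ as $M$. Fix the null coordinate by $2x-r=2-L$ on the initial slice for $r\ge1/2$, and extend it smoothly. Cauchy stability gives the solution on the part $x\le\frac32x_c$, $t\ge2-L$ of the core.

The surface of the short-time solution starts with a 2-jet close to that of $B$. Continue a short piece of it to a smooth curve $\tilde B=\{x=\tilde x(r)\}$ which is $C^2$-close to $B$.

Consider the region bounded by $S$, by $\tilde B$, by $r=1$ and by the line $G=\{x=2x_cr\}$. The line $G$ lies in the part of the core just treated, and in $D^-$. It is a flow line of (12), hence lies between the two sound directions. Towards the future only $I_+$ enters through $G$, while $I_-,\mu,\beta$ enter through $\tilde B$.

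On $G$ take $I_+$ from the perturbed core. On $\tilde B$ impose

$$I_-=I_+,\qquad\mu=1,\qquad e^\beta=-\frac{w}{(1-Fw)\,\tilde x'(r)} .$$

These conditions say that $\tilde B$ is a flow line with $p=0$ and constant mass.

The function $\tau=-(r-1)/(2x+L-3)$ increases towards the future along every characteristic, from $-1$ on $S$ to $0$ on $r=1$. Straightening the sides gives a mixed problem as in Lemma 4 c). Its corner conditions hold because the short-time solution satisfies the boundary conditions near the corners.

We obtain a smooth solution $C^1$-close to the unperturbed one. By uniqueness it agrees with the perturbed core on their overlap. Each segment $x=\text{const}$ ends on $S$ or $\tilde B$, so Einstein's equations hold by Lemma 2. The inequality $\rho>\rho_b$ persists, since $\partial_x\rho<0$ on $B$. The exterior and the horizon are now constructed as in Theorem 8. ∎

## 5. Transition data

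*Proof of Lemma 3.* Put $\partial=w\partial_\xi$ and $\mathcal L_\pm=r(\partial_r-k^{\pm1}\partial)$. Equation (11) reads $\mathcal L_\pm I_\pm=1-k^{\pm1}$. Define

$$Y_\pm=rk^{\pm1}\partial I_\pm,\qquad Z_\pm=\partial Y_\pm,\qquad\Lambda=r\partial_r\log w=Y_++Y_-+2-k-k^{-1}.$$

Since $[\mathcal L_\pm,\partial]=\Lambda\partial$, we obtain

$$\mathcal L_\pm Y_\pm=(\Lambda+1)Y_\pm, \tag{19}$$

$$\mathcal L_\pm Z_\pm=(2\Lambda+1)Z_\pm+Y_\pm(Z_++Z_-). \tag{20}$$

Each of (12), (13) has a constant value $Y^*$ of $Y=(Y_+,Y_-)$, with $\Lambda=-1$. The frozen solution has $Y=0$. The ordinary differential equation

$$r\,\frac{dY}{dr}=(\Lambda+1)Y \tag{21}$$

preserves rays through the origin and has equilibria at $0$ and $Y^*$. *Hence the segment from $0$ to $Y^*$ is invariant.* We choose data which run slowly along this segment.

Let $\theta:\mathbb R\to[0,1]$ be smooth. For $\mathbf U^{\rm out}$ take $\theta=0$ on $]-\infty,0]$ and $\theta=1$ on $[1,\infty[$. For $\mathbf U^{\rm in}$ take its mirror image. For small $\alpha>0$ prescribe at $r=1$, in terms of a parameter $\sigma\in\mathbb R$,

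$$I_\pm=k^{\mp1}Y_\pm^*\int_0^\sigma\theta(\alpha\sigma')\,d\sigma',\qquad d\xi=w\,d\sigma. \tag{22}$$

Initially $\partial=\partial_\sigma$, so $Y=\theta(\alpha\sigma)Y^*$ and $|Z|\le C\alpha$. Here and below $C$ is independent of $\alpha$.

Moreover, $\partial_\xi w=5\theta$ for $\mathbf U^{\rm out}$ and $\partial_\xi w=-\theta$ for $\mathbf U^{\rm in}$. In both cases $w\ge1$, and $\sigma\mapsto\xi$ is a diffeomorphism of $\mathbb R$. Choose its constant of integration so that $w=5\xi$, respectively $w=-\xi$, on the half-line where $\theta=1$. There the data are exactly of the form (13), respectively (12). On the opposite half-line they are those of (14).

The functions $J_\pm=I_\pm-I_\pm|_{r=1}$ of $(r,\sigma)$ satisfy a diagonal system with zero data, since $\partial=e^{J_++J_-}\partial_\sigma$. Its coefficients and all their derivatives are bounded uniformly in $\sigma$. A smooth solution therefore exists as long as $J$ and $\partial_\sigma J$ stay bounded. Because $r\partial_rJ_\pm=Y_\pm+1-k^{\pm1}$, it suffices to bound $Y$.

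Suppose $|Y|\le|Y^*|+1$ on $[1,r_1]\times\mathbb R$, where $r_1\le L$. Equation (20) is linear and homogeneous in $Z$. Integration along characteristics and Gronwall's inequality give $|Z|\le C\alpha$. At fixed $\sigma$, (19) reads

$$r\partial_rY_\pm=(\Lambda+1)Y_\pm+rk^{\pm1}Z_\pm .$$

Thus $Y$ stays within $C\alpha$ of a solution of (21) lying on the invariant segment, and $|Y|\le|Y^*|+C\alpha$. For small $\alpha$ this improves the assumed bound. So the solution exists up to $r=L$.

Boundedness of $J$ gives $w\le \text{const}\cdot(1+|\xi|)$ and bounded characteristic speeds in $\sigma$. By Lemma 4 a), the solution coincides with the explicit ones for large $|\xi|$. ∎

## Appendix A.

*Proof of Lemma 2.* The passage to a $\delta$-chart is a substitution, so let $\delta=1$. With $v=2Mx$, three of Einstein's equations for (6) are (cf. [2, Section 2])

$$\partial_R\beta=4\pi R\,T_{RR},\qquad\partial_Rm=-4\pi R^2\,T^v{}_v,\qquad\partial_vm=4\pi R^2\,T^R{}_v .$$

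For $T=nh\,u\otimes u+pg$ these are (9) and (10).

In spherical symmetry $\operatorname{div}T=0$ is equivalent to $\operatorname{div}(nu)=0$ and $d(hu^\flat)=0$, that is,

$$\partial_r\!\left[r^2ne^\beta(1-z)w^{-1/2}\right]=\partial_x\!\left[r^2nw^{1/2}\right],\qquad\partial_r\!\left[he^\beta(1+z)w^{-1/2}\right]=-\partial_x\!\left[hw^{1/2}\right].$$

Put $\psi=\frac12\log w$ and use (4). With subscripts denoting derivatives, these become

$$(1-z)\Phi_r-c(1+z)\psi_r=e^{-\beta}w(\Phi_x+c\psi_x)-c(1-z)(2/r+\beta_r)+cwF_r,$$

$$(1-z)\psi_r-c(1+z)\Phi_r=e^{-\beta}w(\psi_x+c\Phi_x)+(1+z)\beta_r+wF_r .$$

The second equation plus or minus the first is (8).

Conversely, assume (8), (9). Let $E$ be the Einstein tensor minus $8\pi T$. It is divergence free, and (9) gives $E^{vv}=E^{vR}=0$. So $E$ is the sum of $q\,\partial_R\otimes\partial_R$ and $P$ times the inverse metric of the orbits, for some functions $q,P$.

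Since $\partial_R$ is pregeodesic, the divergence of the first term is parallel to $\partial_R$. The divergence of the second is $-2P\,\nabla R/R$, and $\nabla R$ is not parallel to $\partial_R$. Hence $P=0$, and $q$ satisfies a linear homogeneous equation along $x=\text{const}$. As (10) is equivalent to $q=0$, part a) follows.

For b), by (7) the condition $u(\mu)=0$ means $e^{-\beta}w\,\partial_x\mu=(1-z)\,\partial_r\mu$. With (9) and $p=0$ this is (10). ∎

## Appendix B.

*Proof of Lemma 4.* We use the classical local theory [16, 17]. The Cauchy problem on a determinate domain, and the mixed problem in c), have unique smooth local solutions. These continue smoothly as long as $\mathbf U$ stays in a compact subset of the domain of the coefficients, $\partial_y\mathbf U$ stays bounded, and the sides keep their character. This gives a) and reduces b), c) to an a priori estimate.

Put $W=(\mathbf U,\partial_y\mathbf U)$. Differentiating (15) gives a diagonal system

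$$(\partial_\tau-\lambda_i\partial_y)W_i=Q_i(\tau,y,W),$$

where $Q$ contains at most first derivatives of the coefficients. Let bars refer to the unperturbed problem, and let $\zeta$ be the $C^1$-size of the variation. Then

$$(\partial_\tau-\lambda_i\partial_y)(W_i-\bar W_i)=Q_i(W)-\bar Q_i(\bar W)+\left[\lambda_i(\mathbf U)-\bar\lambda_i(\bar{\mathbf U})\right]\partial_y\bar W_i .$$

Let $\Delta(\tau)$ be the supremum of $|W-\bar W|$ up to time $\tau$. While $\Delta$ is below a fixed small number, $D$ is determinate and the right side is bounded by $C(\Delta+\zeta)$. Integration along backward characteristics gives

$$\Delta(\tau)\le C\zeta+C\int_{\tau_0}^\tau\Delta ,$$

so $\Delta\le C'\zeta$. For small $\zeta$ this closes the continuity argument and proves b).

For c), differentiate the boundary conditions in $\tau$ and use (15) with $\lambda_j\ne0$. On each side this bounds the entering components of $W-\bar W$ by a constant times the sum of $\zeta$ and the leaving components.

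Divide $[\tau_0,\tau_1]$ into finitely many intervals, each too short for a characteristic to meet the sides twice. On each interval estimate first the leaving components on the sides, then the entering ones, and then all components in the interior. Gronwall's inequality again yields $\Delta\le C'\zeta$. ∎
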